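# Tensor ideals and local dualisable objects in finite symmetric tensor categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal C$ be a finite symmetric tensor category over an algebraically closed field of positive characteristic, with finitely generated cohomology. We prove the tensor product property for support varieties in $\mathcal C$, and classify the thick and the localising tensor ideals of its derived and stable categories. In each minimal localising ideal we determine the dualisable objects and their Balmer spectrum. These results apply unconditionally to all finite supergroup schemes. We also prove, for every noetherian tensor triangulated category, that strong generation passes from compact objects to local dualisable objects.

## 1. Introduction

Benson, Iyengar, Krause and Pevtsova [BIKP3] describe a programme for a tensor triangulated category: find its minimal localising ideals, and then determine the dualisable objects in each of them. We carry out both steps for finite symmetric tensor categories with finitely generated cohomology.

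Throughout, $k$ is an algebraically closed field of characteristic $p>0$. Ideals, spectra, localisations, completions and lengths for graded rings are taken in the graded sense.

A finite symmetric tensor category $\mathcal C$ over $k$ satisfies **Fg** if $\operatorname{Ext}^*_{\mathcal C}(\mathbf 1,\mathbf 1)$ is a finitely generated algebra and each $\operatorname{Ext}^*_{\mathcal C}(\mathbf 1,X)$ is a finitely generated module over it. Etingof and Ostrik [EO1] conjecture that this always holds. It holds for finite group schemes [FS] and finite supergroup schemes [Dr].

Put $R=\operatorname{Ext}^{\rm ev}_{\mathcal C}(\mathbf 1,\mathbf 1)$, and let $G$ be the sum of the simple objects. Let $\mathcal T(\mathcal C)$ be the ind-completion of the stable $\infty$-category $D^b(\mathcal C)$. Its homotopy category is the homotopy category of complexes of injective ind-objects [Kr]. For $X\in D^b(\mathcal C)$, the *support variety* $V(X)\subseteq \operatorname{Spec}R$ is the zero set of the annihilator of $\operatorname{End}^*(X)$.

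**Theorem A.** *Let $\mathcal C$ be a finite symmetric tensor category over $k$ satisfying Fg.*

1. *The comparison map $\operatorname{Spc}D^b(\mathcal C)\to\operatorname{Spec}R$ is a homeomorphism, and the stable category of $\mathcal C$ has Balmer spectrum $\operatorname{Proj}R$. Thus thick tensor ideals correspond to specialisation closed subsets.*
2. *$V(X\otimes Y)=V(X)\cap V(Y)$ for all $X,Y\in D^b(\mathcal C)$.*
3. *For each $\mathfrak p\in\operatorname{Spec}R$, the category $\Gamma_{\mathfrak p}\mathcal T(\mathcal C)$ of $\mathfrak p$-local $\mathfrak p$-torsion objects is a minimal localising ideal. Localising ideals of $\mathcal T(\mathcal C)$ correspond to subsets of $\operatorname{Spec}R$. Those of the big stable category correspond to subsets of $\operatorname{Proj}R$.*

**Theorem B.** *In the same situation, $X\in\Gamma_{\mathfrak p}\mathcal T(\mathcal C)$ is dualisable in that category if and only if $\operatorname{Hom}^*(G,X)$ is artinian over $R_{\mathfrak p}$. The category of these dualisable objects is strongly generated by $\Gamma_{\mathfrak p}G$, and its Balmer spectrum is $\operatorname{Spec}\widehat{R_{\mathfrak p}}$.*

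**Corollary.** *Theorems A and B hold for the representations of every finite group scheme and every finite supergroup scheme over $k$.*

Call a rigidly compactly generated tensor triangulated category $\mathcal T$ *noetherian* if $R=\operatorname{End}^{\rm ev}(\mathbf 1)$ is noetherian and $\operatorname{Hom}^*(X,Y)$ is finitely generated over $R$ for all compact $X,Y$. Write $\operatorname{thick}_d(G)$ for the retracts of objects built from $d$ layers, each a finite sum of shifts of $G$. The next theorem answers, for all noetherian categories, the question on strong generation asked in [BIKP3, §4].

**Theorem C.** *Let $\mathcal T$ be noetherian with $\mathcal T^c=\operatorname{thick}_d(G)$. For $X\in\Gamma_{\mathfrak p}\mathcal T$ the following are equivalent:*

1. *$X$ is dualisable in $\Gamma_{\mathfrak p}\mathcal T$;*
2. *$\operatorname{Hom}^*(G,X)$ is artinian over $R_{\mathfrak p}$;*
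3. *the Koszul object $X/\!/\mathfrak p$ is compact in $\mathcal T_{\mathfrak p}$;*
4. *$X\in\operatorname{thick}_{2d}(\Gamma_{\mathfrak p}G)$.*

### Previous results

The classifications in Theorem A were known for finite groups [BCR, BIK3], finite group schemes [FP, BIKP1] and *unipotent* finite supergroup schemes [BIKP2]. Those proofs rest on detection theorems specific to the class in question, such as that of Suslin, Friedlander and Bendel [SFB].

Bergh, Plavnik and Witherspoon ask when the tensor product property (2) holds. They prove it for symmetric categories in characteristic zero [BPW1] and show that it can fail without a braiding [BPW2]. For symmetric categories, statement (1) is a conjecture of Nakano, Vashaw and Yakimov [NVY]. The spectrum for the single category $\mathrm{Ver}_8^+$ was computed recently in [AAMM].

Theorem B was proved for finite groups in [BIKP4, BIKP5], following the case of commutative rings in [BIKP3].

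To my knowledge, Theorem A is new already for general finite supergroup schemes, and Theorem B for general finite group schemes. We do not prove Fg, and our method needs a symmetry, not just a braiding.

### The method

We use no $\pi$-points or fibre functors. The only classifications we import are those for symmetric groups and polynomial rings.

For an infinitesimal commutative algebra $B$, we approximate the localisation away from $B$ by equivariant tensor powers (§5). These have uniformly bounded generic size (§4). So the localisation is locally dualisable by Theorem C, and this forces the support of $B$ to be cut out by cohomology classes (§3). Étale descent removes the infinitesimal hypothesis (§6). Applying the result to the diagonal of $\mathcal C\boxtimes\mathcal C$ reduces everything to a polynomial ring (§7).

The bound is modelled on Huneke and Sharp's use of Frobenius to bound Bass numbers of local cohomology [HS]. Equivariant tensor powers also underlie the Evens norm and the Frobenius functors of [EO2, CF].

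## 2. Standard facts

**Supports** [Ba1, Ba2; BIKP5, §2]. Let $\mathcal K$ be an essentially small rigid tensor triangulated category with $\operatorname{End}^*(\mathbf 1)$ noetherian, and let $R$ be the even part of this ring. Write $\langle X\rangle$ for the thick ideal generated by $X$. Then $\langle X^\vee\rangle=\langle X\rangle$. Moreover $Y\in\langle X\rangle$ if and only if $\operatorname{supp}Y\subseteq\operatorname{supp}X$ in $\operatorname{Spc}\mathcal K$.

Let $X/\!/x$ be the cone of $x:\Sigma^{-|x|}X\to X$, and define $X/\!/\mathfrak a$ by iterating over generators of an ideal $\mathfrak a$. The comparison map $\rho:\operatorname{Spc}\mathcal K\to\operatorname{Spec}R$ is continuous and surjective, and
$$\operatorname{supp}(\mathbf 1/\!/\mathfrak a)=\rho^{-1}V(\mathfrak a),\qquad \langle\mathbf 1/\!/\mathfrak a\rangle=\{Y: V(Y)\subseteq V(\mathfrak a)\}.$$

Call $X$ **saturated** if $\langle X\rangle=\langle\mathbf 1/\!/\mathfrak a\rangle$ for some $\mathfrak a$. Equivalently, $\operatorname{supp}X=\rho^{-1}V(X)$. Equivalently again, $\langle X\rangle$ contains every $Y$ with $V(Y)\subseteq V(X)$. Finite direct sums and exact tensor functors preserve saturated objects. If every object is saturated then $\rho$ is a homeomorphism, since supports separate points and form a basis of closed sets.

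**Local objects** [BIK1; BIKP4, §§2–3]. Let $\mathcal T$ be noetherian. Its localisation $\mathcal T_{\mathfrak p}$ is noetherian, and $\operatorname{Hom}^*(M,Y_{\mathfrak p})=\operatorname{Hom}^*(M,Y)_{\mathfrak p}$ for compact $M$. If $\mathcal T^c=\operatorname{thick}_d(G)$, then $(\mathcal T_{\mathfrak p})^c=\operatorname{thick}_d(G_{\mathfrak p})$.

The localising ideal $\Gamma_{\mathfrak p}\mathcal T$ is generated by $\mathbf 1_{\mathfrak p}/\!/\mathfrak p$. Its compact objects form the thick ideal that this object generates in $(\mathcal T_{\mathfrak p})^c$. An object $Y$ vanishes if all $\Gamma_{\mathfrak p}Y$ do. For compact $X$, we have $\Gamma_{\mathfrak p}X\ne0$ exactly when $\mathfrak p\in V(X)$.

If $\mathfrak p=(x_1,\dots,x_r)$, the unit of $\Gamma_{\mathfrak p}\mathcal T$ is
$$\Gamma_{\mathfrak p}\mathbf 1=\operatorname{hocolim}_j K_j^\vee,\qquad K_j=\mathbf 1_{\mathfrak p}/\!/(x_1^j,\dots,x_r^j).\tag{2.1}$$
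By noetherianity, the tower $\operatorname{Hom}^*(\mathbf 1,K_j)$ is pro-isomorphic to $\operatorname{End}^*(\mathbf 1)_{\mathfrak p}/(x_1^j,\dots,x_r^j)$. The Milnor sequence therefore identifies $\operatorname{End}^*(\Gamma_{\mathfrak p}\mathbf 1)$ with the completion of $\operatorname{End}^*(\mathbf 1)_{\mathfrak p}$. This ring is noetherian, and its even part is the local ring $\widehat{R_{\mathfrak p}}$. In particular, $\Gamma_{\mathfrak p}\mathbf 1$ is indecomposable.

**Finite localisations** [BF]. A compact object $X$ determines a triangle
$$e_X\to\mathbf 1\to f_X,$$
with $e_X$ in the localising subcategory generated by $\langle X\rangle$ and $\operatorname{Hom}^*(\langle X\rangle,f_X)=0$. We have $e_X\otimes f_X=0$. A compact $Y$ lies in $\langle X\rangle$ if and only if $Y\otimes f_X=0$. A coproduct-preserving exact tensor functor $u^*$ takes $f_X$ to $f_{u^*X}$.

## 3. Local dualisability and saturation

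Let $\mathcal T$ be noetherian with $\mathcal T^c=\operatorname{thick}_d(G)$. A *ghost* is a map killed by $\operatorname{Hom}^*(G,-)$. By induction on the number of layers, a composite of $d$ ghosts is killed by $\operatorname{Hom}^*(M,-)$ for every compact $M$. The next argument goes back to Bondal and Van den Bergh [BV].

**Lemma 3.1.** *If $\operatorname{Hom}^*(G,Y)$ is finitely generated over $R$, then $Y$ is compact.*

*Proof.* Choosing finitely many generators at each stage, construct ghosts $Y=Y_0\to Y_1\to\cdots$ whose fibres are finite sums of shifts of $G$. The fibre $C_i$ of $Y\to Y_i$ is compact.

Write $\underline Z$ for the restriction of $\operatorname{Hom}(-,Z)$ to $\mathcal T^c$. The map $\underline{C_d}\to\underline Y$ is onto, and its kernel is the image of $\underline{\Sigma^{-1}Y_d}$. This kernel maps to zero in $\underline{C_{2d}}$, because $Y_d\to Y_{2d}$ is a composite of $d$ ghosts. Hence $\underline{C_{2d}}\to\underline Y$ splits. The corresponding summand of $C_{2d}$ maps isomorphically to $Y$. ∎

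**Proof of Theorem C.** Replace $\mathcal T$ by $\mathcal T_{\mathfrak p}$, and write $\Gamma=\Gamma_{\mathfrak p}$ and $\widehat R=\widehat{R_{\mathfrak p}}$.

Dualisable objects form a thick subcategory containing $\Gamma G$, so (4) implies (1). A dualisable object tensored with a compact one is compact, so (1) implies (3).

*(2)⇔(3).* Let $Y\in\Gamma\mathcal T$, $x\in\mathfrak p$ and $N=\operatorname{Hom}^*(G,Y)$. Up to shifts there is an exact sequence
$$0\to N/xN\to\operatorname{Hom}^*(G,Y/\!/x)\to(0:_Nx)\to0.$$
The module $N$ is $x$-power torsion, so by Melkersson's criterion [Me] it is artinian if and only if $(0:_Nx)$ is. Iterating, (2) holds if and only if $\operatorname{Hom}^*(G,X/\!/\mathfrak p)$ is artinian. This module is killed by a power of $\mathfrak p$, so it is artinian if and only if it is finitely generated. Now apply Lemma 3.1.

*(3)⇒(4).* The objects satisfying (3) form a thick subcategory $\mathcal F$ containing $\Gamma G$. We make two claims about $X\in\mathcal F$.

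(a) *$\operatorname{Hom}^*(X,-)$ kills every composite of $2d$ ghosts.*

By (2.1), $X$ is the homotopy colimit of the compact objects $X\otimes K_j^\vee$. It is thus the cone of a map between two coproducts of compact objects, which gives (a).

(b) *$\operatorname{Hom}^*(\Gamma G,X)$ is finitely generated over $\widehat R$.*

This holds for the compact torsion object $X/\!/\mathfrak p$, since $\operatorname{Hom}^*(\Gamma G,X/\!/\mathfrak p)=\operatorname{Hom}^*(G,X/\!/\mathfrak p)$. So it suffices to pass from $Y/\!/x$ to $Y$, for $x\in\mathfrak p$.

Put $N=\operatorname{Hom}^*(\Gamma G,Y)$. Then $N/xN$ embeds in $\operatorname{Hom}^*(\Gamma G,Y/\!/x)$, so it is finitely generated. Choose a finite free $\widehat R$-module $F$ and a map $F\to N$ whose cokernel $N'$ satisfies $xN'=N'$. Since $(\Gamma G)[x^{-1}]=0$, the Milnor sequence gives $\operatorname{Ext}^*_R(R[x^{-1}],N)=0$; that is, $N$ is derived $x$-complete. So is $F$, and hence so is the cokernel $N'$. As $x$ acts surjectively on $N'$, this forces $N'=0$, proving (b).

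Using (b), construct maps $X=X_0\to X_1\to\cdots$ in $\mathcal F$ that are killed by $\operatorname{Hom}^*(\Gamma G,-)$ and whose fibres are finite sums of shifts of $\Gamma G$. Let $\Lambda=\mathcal Hom(\Gamma\mathbf 1,-)$ be the right adjoint of $\Gamma$. The maps $\Lambda X_i\to\Lambda X_{i+1}$ are ghosts, and $\operatorname{Hom}(X,\Lambda X_i)=\operatorname{Hom}(X,X_i)$. By (a), the map $X\to X_{2d}$ is zero. Hence $X$ is a retract of its fibre, which lies in $\operatorname{thick}_{2d}(\Gamma G)$. ∎

**Proposition 3.2.** *Let $X$ be compact.*

1. *Suppose $\operatorname{Hom}^*(M,f_X)_{\mathfrak p}$ has finite length for every prime $\mathfrak p$ and every compact $M$ with $V(M)\subseteq V(\mathfrak p)$. Then $X$ is saturated.*
2. *If $X$ is saturated, then $\operatorname{Hom}^*(M,f_X)_{\mathfrak p}$ has finite length whenever $M$ is compact and $\operatorname{End}^*(M)_{\mathfrak p}$ has finite length.*

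*Proof.* (1) Fix $\mathfrak p$ and put $F=\Gamma_{\mathfrak p}f_X$. Take $M=G\otimes(\mathbf 1/\!/\mathfrak p)^\vee$ in the hypothesis. Lemma 3.1 then shows that $F/\!/\mathfrak p$ is compact in $\mathcal T_{\mathfrak p}$. By Theorem C, $F$ has a dual $F^\vee$ in $\Gamma_{\mathfrak p}\mathcal T$.

Since $F^\vee$ is a retract of $F^\vee\otimes F\otimes F^\vee$, we have $F^\vee\otimes e_X=0$. So $\operatorname{Hom}(F,\Sigma\Gamma_{\mathfrak p}e_X)=0$, and
$$\Gamma_{\mathfrak p}\mathbf 1\cong\Gamma_{\mathfrak p}e_X\oplus\Gamma_{\mathfrak p}f_X .$$
One summand vanishes, because $\Gamma_{\mathfrak p}\mathbf 1$ is indecomposable. If $\mathfrak p\in V(X)$, then $X\otimes\Gamma_{\mathfrak p}e_X=\Gamma_{\mathfrak p}X\neq0$, so $\Gamma_{\mathfrak p}f_X=0$.

Now let $Y$ be compact with $V(Y)\subseteq V(X)$. Then $\Gamma_{\mathfrak p}(Y\otimes f_X)=0$ for all $\mathfrak p$. Thus $Y\otimes f_X=0$ and $Y\in\langle X\rangle$.

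(2) If $\mathfrak p\notin V(X)$, the module is $\operatorname{Hom}^*(M,\mathbf 1)_{\mathfrak p}$, which has finite length. If $\mathfrak p\in V(X)$, then $\mathbf 1/\!/\mathfrak p\in\langle X\rangle$. So $f_X$ annihilates $\Gamma_{\mathfrak p}\mathcal T$, which contains $M^\vee_{\mathfrak p}$, and the module is zero. ∎

These results apply to $\mathcal T(\mathcal A)$ for any finite symmetric tensor category $\mathcal A$ with Fg. Indeed, the radical filtration of complexes gives $D^b(\mathcal A)=\operatorname{thick}_d(G)$, where $d$ is the Loewy length of a projective generator.

## 4. A uniform bound for equivariant tensor powers

For a graded vector space $N$, put $P(N)=\sum_i(\dim N^i)s^i$, regarded as a function of $s\in(0,1)$.

Let $E=(\mathbb Z/p)^n$, with $n\ge1$ and basis $g_1,\dots,g_n$. Then $P(H^*(E,k))=(1-s)^{-n}$. Put $x_i=g_i-1$, and $z_\lambda=\sum\lambda_ix_i\in kE$ for $0\ne\lambda\in k^n$. For a finite-dimensional $kE$-module $W$, let $b_\lambda(W)$ be the number of Jordan blocks of $z_\lambda$ on $W$ of size less than $p$.

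**Lemma 4.1.**

1. *$b_\lambda$ is additive on direct sums and subadditive on extensions.*
2. *If the $\lambda_i$ are linearly independent over $\mathbb F_p$, then $b_\lambda$ vanishes on modules induced from proper subgroups.*
3. *$\limsup_{s\to1}(1-s)^nP(H^*(E,W))\le b_\lambda(W)$.*
4. *Given $W$, there is a dense open set of $\lambda$ such that $b_\lambda(W^{\otimes m})\ge b_\lambda(W)^m$ for all $m$.*

*Proof.* Let $\Theta=k[z_\lambda]\cong k[z]/(z^p)$. Then $b_\lambda(W)=\dim\operatorname{Ext}^j_\Theta(k,W)$ for all $j>0$, which gives (1).

In (2), the hypothesis gives $kE=\Theta\otimes kE'$ for every maximal subgroup $E'$. So modules induced from $E'$ are free over $\Theta$.

For (3), write $kE=\Theta\otimes\Theta'$ with $\Theta'\cong k[(\mathbb Z/p)^{n-1}]$. The change of rings spectral sequence gives
$$P(H^*(E,W))\le(1-s)^{1-n}\Big(\dim W+b_\lambda(W)\frac{s}{1-s}\Big).$$

Part (4) follows from the theory of generic Jordan types [FPS]. Here is a direct proof. Take $\lambda$ in the open set where every power of $z_\lambda$ has its maximal rank on $W$. Put $O=k[[\epsilon_1,\dots,\epsilon_n]]$, and let $Z=z_\lambda+\sum\epsilon_ix_i$ act on $W\otimes O$.

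Each $Z^j$ has the same rank over the fraction field as over the residue field. So its cokernel is free, and $\ker Z^j$ surjects onto $\ker z_\lambda^j$. Lifting generators of the Jordan blocks and using Nakayama's lemma, we obtain an $O$-linear automorphism conjugating $Z$ to $z_\lambda\otimes1$.

Given another module $W'$, let $\epsilon_i$ act on it as $\lambda_ix_i$. On
$$W\otimes W'=(W\otimes O)\otimes_OW'$$
the diagonal action of $z_\lambda$ is $Z+1\otimes z_\lambda$. Our automorphism commutes with $1\otimes z_\lambda$, so this action is conjugate to $z_\lambda\otimes1+1\otimes z_\lambda$. A tensor product of two blocks of size less than $p$ has dimension prime to $p$, so it contains such a block. Hence $b_\lambda(W\otimes W')\ge b_\lambda(W)b_\lambda(W')$ for every $W'$, and (4) follows. ∎

Let $\mathcal A$ be a finite symmetric tensor category, with simple objects $G_i$ and projective covers $\Pi_i$. The functor $\omega=\operatorname{Hom}(\bigoplus\Pi_i,-)$ is exact, and $\dim\omega Y=\operatorname{length}Y$.

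Let $\mathcal A^E=\mathcal A\boxtimes\operatorname{Rep}E$ be the category of objects with an action of $E$. Write
$$N_EX=X^{\otimes E}\in\mathcal A^E,$$
where $E$ permutes the $|E|$ factors by translation.

**Proposition 4.2.** *For all $X\in\mathcal A$ and all $E=(\mathbb Z/p)^n$,*
$$\limsup_{s\to1}\,(1-s)^nP\big(H^*(E,\omega N_EX)\big)\le\operatorname{FPdim}X .$$

The point is that the bound does not depend on $E$.

*Proof.* The biexact functor $(Y,Y')\mapsto\omega(Y\otimes Y')$ is represented by a projective object of $\mathcal A\boxtimes\mathcal A$. The multiplicity of $\Pi_i\boxtimes\Pi_j$ in this object is $\operatorname{length}(G_i\otimes G_j)\ge1$. So $\omega Y\otimes\omega Y'$ is a *natural* direct summand of $\omega(Y\otimes Y')$. Putting $W=\omega N_EX$, we conclude that $W^{\otimes m}$ is a $kE$-summand of $\omega N_E(X^{\otimes m})$.

Choose $\lambda$ satisfying Lemma 4.1(2), and Lemma 4.1(4) for $W$. Let $Y\in\mathcal A$ have composition factors $Y_1,\dots,Y_l$. Then $N_EY$ has an $E$-stable filtration with associated graded object
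$$\bigoplus_{\phi:E\to\{1,\dots,l\}}\ \bigotimes_{g\in E}Y_{\phi(g)}.$$
The nonconstant $\phi$ contribute objects induced from proper subgroups. Hence $b_\lambda(\omega N_EY)\le c\cdot\operatorname{length}Y$, where $c=\max_ib_\lambda(\omega N_EG_i)$. Therefore
$$b_\lambda(W)^m\le b_\lambda\big(\omega N_E(X^{\otimes m})\big)\le c\cdot\operatorname{length}(X^{\otimes m})\le c\,(\operatorname{FPdim}X)^m .$$
Taking $m$-th roots and letting $m\to\infty$ gives $b_\lambda(W)\le\operatorname{FPdim}X$. Now apply Lemma 4.1(3). ∎

## 5. Infinitesimal algebras are saturated

Call a nonzero commutative algebra $B$ in $\mathcal A$ **infinitesimal** if the ideal $\mathfrak n=\ker(B\otimes B\to B)$ is nilpotent. Fix such a $B$, with unit $\eta$.

Let $I=[\mathbf 1\xrightarrow{\eta}B]$, in degrees $0$ and $1$, and let $\xi:I\to\mathbf 1$ be the projection. Then $I\simeq\Sigma^{-1}Q$, where $Q=B/\mathbf 1$. Put $J=I^\vee$. Since $\eta\otimes B$ is split injective, $\xi\otimes B=0$ in $D^b(\mathcal A)$. The cone of $\mathbf 1\to J^{\otimes a}$ lies in $\langle B\rangle$. These two facts give
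$$f_B=\operatorname{hocolim}(\mathbf 1\to J\to J^{\otimes2}\to\cdots).\tag{5.1}$$

The formula $N_EX=X^{\otimes E}$ makes sense for bounded complexes and preserves quasi-isomorphisms. So it defines a monoidal, non-additive functor $N_E:D^b(\mathcal A)\to D^b(\mathcal A^E)$. We regard objects of $\mathcal A$ as objects of $\mathcal A^E$ with trivial action.

The next two lemmas are analogues of the fact that the Frobenius powers of an ideal are cofinal with its ordinary powers.

**Lemma 5.1.** *The cone of $N_E\xi$ lies in the thick ideal generated by $B$ in $D^b(\mathcal A^E)$.*

*Proof.* The term of $N_EI$ in degree $j$ is $\bigoplus_\sigma B^{\otimes\sigma}$, where $\sigma$ runs over the $j$-element subsets of $E$. The group acts by signed permutations, and $N_E\xi$ is the projection onto degree $0$. So it suffices to treat the terms with $j\ge1$.

The kernel $\mathfrak n_\sigma$ of the multiplication $B^{\otimes\sigma}\to B$ is generated by finitely many copies of $\mathfrak n$, so it is nilpotent. The subobjects $\bigoplus_\sigma\mathfrak n_\sigma^i$ form a finite $E$-stable filtration whose quotients are $B$-modules in $\mathcal A^E$. Any $B$-module $Y$ is a retract of $B\otimes Y$ as an object, and so lies in $\langle B\rangle$. ∎

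**Lemma 5.2.** *For each $a\ge1$ there is an elementary abelian $p$-group $E$ such that $N_E\xi$ factors through $\xi^{\otimes a}:I^{\otimes a}\to\mathbf 1$ in $D^b(\mathcal A^E)$.*

*Proof.* *Step 1: multiplication on fibres.* Let $g:A\to A'$ be a map of possibly nonunital commutative algebras in $\mathcal A$. Define a cosimplicial nonunital commutative algebra $F(g)$ as the pullback of
$$A\xrightarrow{(g,0)}A'\times A'\longleftarrow(A')^{\Delta^1},$$
where the right-hand map is evaluation at the two endpoints. Its normalised complex is $\operatorname{fib}g=[A\to A']$.

Levelwise multiplication $F(g)^{\otimes E}\to F(g)$ is equivariant for the trivial action on the target. The dual Eilenberg–Zilber shuffle map
$$\operatorname{Norm}(F(g)^{\otimes E})\to(\operatorname{Norm}F(g))^{\otimes E}$$
is a natural quasi-isomorphism. It is equivariant because the shuffle map is symmetric. Together these define a morphism
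$$\mu_g:N_E(\operatorname{fib}g)\to\operatorname{fib}g$$
in $D^b(\mathcal A^E)$, natural in $g$.

*Step 2: the case $a=2$.* Choose $E\neq0$ with $\mathfrak n^{|E|}=0$. Naturality for the map of arrows $(\mathbf 1\to B)\to(\mathbf 1\to0)$ gives $\xi\mu_\eta=N_E\xi$.

For the arrow $0\to\mathfrak n$, the levelwise $|E|$-fold multiplication is zero, so $\mu_{0\to\mathfrak n}=0$. Since $B\otimes B=(\mathbf 1\otimes B)\oplus\mathfrak n$, the map of arrows
$$(0\to\mathfrak n)\longrightarrow(B\xrightarrow{\eta\otimes B}B\otimes B)$$
induces a quasi-isomorphism on fibres. Hence $\mu_{\eta\otimes B}=0$.

The map of arrows $\eta\to\eta\otimes B$ induces $I\otimes\eta:I\to I\otimes B$ on fibres. By naturality, $(I\otimes\eta)\mu_\eta=0$. So $\mu_\eta$ lifts along $I\otimes\xi:I\otimes I\to I$, and $N_E\xi=\xi\mu_\eta$ factors through $\xi^{\otimes2}$.

*Step 3: iteration.* Suppose $N_{E'}\xi$ factors through $\xi^{\otimes a}$, and let $E$ be as in Step 2. Apply the functor $N_E$ for the category $\mathcal A^{E'}$. Then $N_{E'\times E}\xi=N_EN_{E'}\xi$ factors through $N_E(\xi^{\otimes a})=(N_E\xi)^{\otimes a}$, and hence through $\xi^{\otimes2a}$. ∎

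**Theorem 5.3.** *Suppose $\mathcal A$ satisfies Fg and $B$ is infinitesimal. For every prime $\mathfrak p$ and every $M\in D^b(\mathcal A)$ with $V(M)\subseteq V(\mathfrak p)$,*
$$\operatorname{length}\operatorname{Hom}^*(M,f_B)_{\mathfrak p}\le\operatorname{FPdim}(Q)\cdot\operatorname{length}\operatorname{Hom}^*(M,G)_{\mathfrak p}<\infty .$$
*In particular, $B$ is saturated.*

*Proof.* Let $H_a$ be the image of $\operatorname{Hom}^*(M,J^{\otimes a})\to\operatorname{Hom}^*(M,f_B)$. By (5.1), these finitely generated $R$-modules form an ascending chain with union $\operatorname{Hom}^*(M,f_B)$. So it suffices to prove the bound for each $H_a$.

Choose $E=(\mathbb Z/p)^n$ as in Lemma 5.2, and put $q=|E|$. The sign character of $E$ is trivial over $k$, so $(N_EI)^\vee\cong\Sigma^qY$ with $Y=N_E(Q^\vee)$. Dualising Lemma 5.2 gives maps
$$\mathbf 1\to J^{\otimes a}\to\Sigma^qY$$
in $\mathcal T(\mathcal A^E)$. The cone of the first map lies in $\langle B\rangle$, and so does the cone of the composite, by Lemma 5.1. Hence $\mathbf 1\to f_B$ extends uniquely over each of $J^{\otimes a}$ and $\Sigma^qY$. It follows that the canonical map $J^{\otimes a}\to f_B$ factors through $\Sigma^qY$.

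Write $\operatorname{Hom}_E$ for morphisms in $\mathcal T(\mathcal A^E)$. For $Z$ with trivial action, the Künneth formula gives $\operatorname{Hom}_E^*(M,Z)=\operatorname{Hom}^*(M,Z)\otimes H^*(E,k)$. Thus $H_a\otimes H^*(E,k)$ is a subquotient of $\operatorname{Hom}^*_E(M,\Sigma^qY)$.

There is a convergent spectral sequence
$$\operatorname{Hom}^i(M,H^j(E,Y))\Longrightarrow\operatorname{Hom}_E^{i+j}(M,Y).$$
The object $H^j(E,Y)\in\mathcal A$ has length $\dim H^j(E,\omega Y)$. Filtering it by simple objects, we obtain
$$P(H_a)(1-s)^{-n}\le s^{-q}\,P(\operatorname{Hom}^*(M,G))\,P(H^*(E,\omega Y)).\tag{5.2}$$

Let $r=\dim R/\mathfrak p$. For a finitely generated $R$-module $N$ supported in $V(\mathfrak p)$, a prime filtration gives
$$\lim_{s\to1}(1-s)^rP(N)=c_{\mathfrak p}\operatorname{length}N_{\mathfrak p},$$
where $c_{\mathfrak p}>0$ depends only on $R/\mathfrak p$. This applies to $H_a$ and to $\operatorname{Hom}^*(M,G)$.

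Multiply (5.2) by $(1-s)^{n+r}$ and let $s\to1$. Proposition 4.2 gives the required bound for $H_a$. Saturation follows from Proposition 3.2(1). ∎

## 6. Removing the infinitesimal hypothesis

We use a theorem of Coulembier, Stroiński and Zorman [CSZ]: an algebra in a finite tensor category is exact if and only if it has no nonzero nilpotent ideal, if and only if it is a finite product of simple algebras.

Consequently, for a simple commutative algebra $A$ in $\mathcal A$, the category $\mathcal A_A$ of $A$-modules is a finite symmetric tensor category. Moreover $\operatorname{FPdim}A\le\operatorname{FPdim}\mathcal A$, by [EGNO, Lemma 6.2.4]. The functor $u^*=A\otimes-$ is exact and faithful, and its right adjoint is the exact forgetful functor $u_*$. If $\mathcal A$ satisfies Fg, adjunction shows that $\mathcal A_A$ does too, and that its even cohomology ring $R_A$ is finite over $R$.

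Call a commutative algebra $L$ **étale of degree $m$** if $A\otimes L\cong A^{\times m}$ as $A$-algebras for some nonzero commutative algebra $A$. Passing to a quotient, we may take $A$ simple. Symmetric tensor functors preserve étale algebras and their degrees. An étale algebra has no nonzero nilpotent ideal. So it is a product of simple étale algebras, whose degrees add up to $m$.

**Lemma 6.1.** *Every nonzero commutative algebra $B$ has an étale subalgebra $L$ such that the kernel of $B\otimes_LB\to B$ is nilpotent.*

*Proof.* Choose a simple commutative algebra $A$ of maximal length. Then the unit is the only simple commutative algebra in $\mathcal A_A$. By [CSZ] and the Chinese remainder theorem, every commutative algebra $C$ in $\mathcal A_A$ is a finite product of algebras of the form $A\oplus(\text{nilpotent ideal})$.

Let $\pi C\cong A^{\times m}$ be the $A$-submodule spanned by the idempotents in $\operatorname{Hom}(\mathbf 1,C)$. The description above shows that
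$$\pi(C\otimes_AC')=\pi C\otimes_A\pi C',$$
and that $C\otimes_{\pi C}C\to C$ has nilpotent kernel.

Take $C=A\otimes B$, and extend $\pi C$ along either of the two maps $A\to A\otimes A$. By the displayed formula, the result is in both cases the $(A\otimes A)$-submodule of $A\otimes A\otimes B$ generated by all idempotents. By faithfully flat descent, $\pi C=A\otimes L$ for a subobject $L\subseteq B$. That $L$ is a subalgebra with the stated properties can be checked after applying $A\otimes-$. ∎

For the rest of this section $\mathcal A$ satisfies Fg.

**Lemma 6.2.** *Étale algebras are saturated.*

*Proof.* Let $L$ be étale of degree $m$, split by a simple algebra $A$. Let $\widetilde L\subseteq L^{\otimes m}$ be the intersection of the kernels of the maps that multiply together two of the factors. This is an ideal in an étale algebra, hence a direct factor. It carries an action of the symmetric group $\mathfrak S_m$, and $A\otimes\widetilde L$ is the algebra of $A$-valued functions on $\mathfrak S_m$.

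It follows, by checking after applying $A\otimes-$, that
$$W\longmapsto(W\otimes\widetilde L)^{\mathfrak S_m}$$
is an exact symmetric tensor functor $\operatorname{Rep}\mathfrak S_m\to\mathcal A$ taking the permutation module $k^m$ to $L$. Every object of $D^b(k\mathfrak S_m)$ is saturated, by [BCR] and [Ba2, Proposition 8.5]. Hence $L$ is saturated. ∎

**Lemma 6.3.** *Let $L$ be simple and étale. If $Y\in D^b(\mathcal A_L)$ is saturated, then so is $X=u_*Y\in D^b(\mathcal A)$.*

*Proof.* We use induction on the degree $m$ of $L$, for all $\mathcal A$ at once. If $m=1$ then $L=\mathbf 1$, so assume $m>1$.

In $\mathcal A_L$, write $u^*L=L\otimes L=\prod L_i$ as a product of simple étale algebras. Multiplication $L\otimes L\to L$ gives a factor of degree one, so every $L_i$ has degree less than $m$. Let $v_i,w_i:L\to L_i$ be the maps from the first and second tensor factors. Then
$$u^*X=(L\otimes L)\otimes_LY=\bigoplus_iv_{i*}w_i^*Y,$$
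which is saturated by induction.

We now check the hypothesis of Proposition 3.2(1) for $X$. Let $V(M)\subseteq V(\mathfrak p)$. Adjunction gives
$$\operatorname{Hom}^*(M\otimes L^\vee,f_X)_{\mathfrak p}=\operatorname{Hom}^*(u^*M,f_{u^*X})_{\mathfrak p}.\tag{6.1}$$
For large $j$, both this module and $\operatorname{End}^*(u^*M)_{\mathfrak p}$ are modules over the artinian ring $(R_L/\mathfrak p^jR_L)_{\mathfrak p}$. Each is therefore the sum of its localisations at the finitely many primes of $R_L$ over $\mathfrak p$. Proposition 3.2(2), applied at these primes, shows that (6.1) has finite length.

If $\mathfrak p\in V(L)$, then $\operatorname{supp}M\subseteq\operatorname{supp}L$ by Lemma 6.2. Thus
$$M\in\langle M\otimes L^\vee\rangle=\operatorname{thick}(M\otimes G\otimes L^\vee).$$
Applying the previous paragraph to $M\otimes G$ shows that $\operatorname{Hom}^*(M,f_X)_{\mathfrak p}$ has finite length.

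If $\mathfrak p\notin V(L)$, then $X_{\mathfrak p}=0$, since $X$ is a retract of $L\otimes X$. So $\operatorname{Hom}^*(M,f_X)_{\mathfrak p}=\operatorname{Hom}^*(M,\mathbf 1)_{\mathfrak p}$, which again has finite length. ∎

**Theorem 6.4.** *Every commutative algebra $B$ in $\mathcal A$ with $\operatorname{Hom}(\mathbf 1,B)=k$ is saturated.*

*Proof.* The subalgebra $L$ of Lemma 6.1 has no nontrivial idempotents, so it is simple. In $\mathcal A_L$ the algebra $B$ is infinitesimal, hence saturated by Theorem 5.3. Now apply Lemma 6.3. ∎

## 7. The diagonal, and the proofs of Theorems A and B

Let $\mathcal C$ satisfy Fg, and put $\mathcal T=\mathcal T(\mathcal C)$. Choose homogeneous generators $r_1,\dots,r_m$ of $R$ of positive degree. Let $S=k[s_1,\dots,s_m]$, with $|s_i|=|r_i|$ and zero differential. It surjects onto $R$. Write $D(S)$ for the derived category of dg $S$-modules. All tensor products below are derived.

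Since $k[s_i]$ is a free associative algebra, a representative of $r_i$ defines an action of $k[s_i]$ on $\mathbf 1\in\mathcal T$. Tensoring these $m$ actions gives an action of $S$ on $\mathbf 1^{\otimes m}=\mathbf 1$. Hence $S$ acts functorially on each $X=X\otimes\mathbf 1$. We obtain exact functors that preserve coproducts:
$$h:\mathcal T\to D(S),\qquad hX=\operatorname{RHom}(\mathbf 1,G\otimes X),$$
$$\Psi:D(S)\to\mathcal T,\qquad \Psi N=N\otimes_SG.$$
Since $G\cong G^\vee$, we have $H^*(hX)=\operatorname{Hom}^*(G,X)$, with $s_i$ acting as $r_i$. We do not need either functor to be monoidal.

**Theorem 7.1.** *For all $X,Y\in\mathcal T$,*
$$Y\in\operatorname{thick}(G\otimes X)\iff hY\in\operatorname{thick}(hX).$$
*The same holds with localising subcategories in place of thick subcategories.*

*Proof.* The simple objects of $\mathcal A=\mathcal C\boxtimes\mathcal C$ are the summands of $G\boxtimes G$. By the Künneth formula, $\mathcal A$ satisfies Fg and $\mathcal T(\mathcal A)=\mathcal T\otimes_k\mathcal T$.

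The tensor product defines a symmetric tensor functor $\Delta^*:\mathcal A\to\mathcal C$. It preserves projectives, so its right adjoint $\Delta_*$ is exact. Then $B=\Delta_*\mathbf 1$ is a commutative algebra in $\mathcal A$ with
$$\operatorname{Ext}^*_{\mathcal A}(\mathbf 1,B)=\operatorname{Ext}^*_{\mathcal C}(\mathbf 1,\mathbf 1).$$
By Theorem 6.4, $B$ is saturated.

Since $B$ is an algebra, a cohomology class annihilates $\operatorname{End}^*(B)$ exactly when it maps to zero in $\operatorname{Ext}^*_{\mathcal A}(\mathbf 1,B)$. So $V(B)$ is the diagonal, which is the zero set of the elements $\delta_i=r_i\otimes1-1\otimes r_i$. (Classes of odd degree impose no further condition, since their squares lie in $R$.) Put
$$\kappa=S\otimes_{S\otimes S}(\mathbf 1\boxtimes\mathbf 1)\cong\bigotimes_i\Big(k[s_i]\otimes_{k[s_i]\otimes k[s_i]}(\mathbf 1\boxtimes\mathbf 1)\Big)\cong\mathbf 1/\!/(\delta_1,\dots,\delta_m).$$
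Saturation says that $\langle B\rangle=\langle\kappa\rangle$, that is,
$$\operatorname{thick}\big(B\otimes(G\boxtimes G)\big)=\operatorname{thick}\big(\kappa\otimes(G\boxtimes G)\big).\tag{7.1}$$

Let $\mathrm{pr}_*=\operatorname{RHom}(\mathbf 1,-)\otimes\mathrm{id}:\mathcal T\otimes_k\mathcal T\to\mathcal T$. It preserves colimits and is right adjoint to $Z\mapsto\mathbf 1\boxtimes Z$. In particular, $\mathrm{pr}_*\Delta_*=\mathrm{id}$. Consider the exact functor
$$F_X(W)=\mathrm{pr}_*\big(W\otimes(X\boxtimes\mathbf 1)\big).$$
The projection formula $B\otimes W\cong\Delta_*\Delta^*W$ gives
$$F_X\big(B\otimes(G\boxtimes G)\big)=G\otimes G\otimes X.$$
The definition of $\kappa$ gives
$$F_X\big(\kappa\otimes(G\boxtimes G)\big)=S\otimes_{S\otimes S}(hX\otimes_kG)=\Psi hX .$$
Apply $F_X$ to (7.1). Since $\operatorname{thick}(G\otimes G)=\operatorname{thick}(G)$, we obtain
$$\operatorname{thick}(G\otimes X)=\operatorname{thick}(\Psi hX)\qquad\text{for every }X\in\mathcal T.$$

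If $hY\in\operatorname{thick}(hX)$, it follows that
$$Y\in\operatorname{thick}(\Psi hY)\subseteq\operatorname{thick}(\Psi hX)=\operatorname{thick}(G\otimes X).$$
The converse holds because $h(G\otimes X)\in\operatorname{thick}(hX)$. Both arguments apply equally to localising subcategories. ∎

Below, $\mathfrak q\subset S$ denotes the preimage of a prime $\mathfrak p\subset R$.

**Proof of Theorem A.** Let $X,Y\in\Gamma_{\mathfrak p}\mathcal T$ with $X\ne0$. Then $hX$ and $hY$ lie in $\Gamma_{\mathfrak q}D(S)$, and $hX\neq0$. The localising subcategory $\Gamma_{\mathfrak q}D(S)$ is minimal [BIK3, §5; DS]. So $hY\in\operatorname{Loc}(hX)$, and Theorem 7.1 gives $Y\in\operatorname{Loc}(G\otimes X)$. Thus $\Gamma_{\mathfrak p}\mathcal T$, which is nonzero, is a minimal localising ideal.

By the local-to-global principle [BIK2, §7], any $X$ generates the same localising ideal as the family of all $\Gamma_{\mathfrak p}X$. So localising ideals correspond to subsets of $\operatorname{Spec}R$.

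Now let $X,Y$ be compact with $V(Y)\subseteq V(X)$. By the classification just proved, $Y$ lies in the localising ideal generated by $X$. So $Y\otimes f_X=0$ and $Y\in\langle X\rangle$. Hence every compact object is saturated, and $\rho$ is a homeomorphism carrying $\operatorname{supp}X$ to $V(X)$. This also proves (2).

Finally, the small and big stable categories are the quotients of $D^b(\mathcal C)$ and $\mathcal T$ by the ideals generated by the projective objects [Kr]. These ideals correspond to the single point $R^{>0}$, which gives the statements about $\operatorname{Proj}R$. ∎

**Proof of Theorem B.** Everything except the computation of the spectrum follows from Theorem C. Let $\mathcal D$ be the category of dualisable objects in $\Gamma_{\mathfrak p}\mathcal T$. It is essentially small and rigid, and its unit has even endomorphism ring $\widehat{R_{\mathfrak p}}$. Write $\widehat V(X)\subseteq\operatorname{Spec}\widehat{R_{\mathfrak p}}$ for the support variety of $X\in\mathcal D$.

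An element of $\widehat{R_{\mathfrak p}}$ that kills $\operatorname{Hom}^*(G,X)$ acts on $X$ as a ghost. It therefore acts nilpotently, by claim (a) in the proof of Theorem C. So
$$\widehat V(X)=V\big(\operatorname{ann}\operatorname{Hom}^*(G,X)\big).\tag{7.2}$$

Theorem C also applies to $D(S)$, because $S$ strongly generates its compact objects by the syzygy theorem. Since $H^*(hX)$ is artinian, $hX$ lies in $\operatorname{thick}(\Gamma_{\mathfrak q}S)$, and the analogue of (7.2) holds for it over $\widehat{S_{\mathfrak q}}$. On a torsion module, the action of a noetherian local ring extends uniquely to its completion. Hence $\widehat V(hX)=\widehat V(X)$ under the closed embedding $\operatorname{Spec}\widehat{R_{\mathfrak p}}\subseteq\operatorname{Spec}\widehat{S_{\mathfrak q}}$.

Thick subcategories of $\operatorname{thick}(\Gamma_{\mathfrak q}S)$ are classified by their supports in $\operatorname{Spec}\widehat{S_{\mathfrak q}}$ [BIKP5, §4]. So if $X,Y\in\mathcal D$ and $\widehat V(Y)\subseteq\widehat V(X)$, then $hY\in\operatorname{thick}(hX)$. Theorem 7.1 now gives
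$$Y\in\operatorname{thick}(G\otimes X)=\operatorname{thick}(\Gamma_{\mathfrak p}G\otimes X).$$
Thus every object of $\mathcal D$ is saturated, and $\operatorname{Spc}\mathcal D\to\operatorname{Spec}\widehat{R_{\mathfrak p}}$ is a homeomorphism. ∎

The Corollary follows from the finite generation theorems [FS, Dr]. For a supergroup scheme, $\mathcal C$ is the category of finite-dimensional supermodules with even morphisms.
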